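\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
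\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Finite Morphisms of Unbounded Degree and Toric Factors]
{Finite Morphisms of Unbounded Degree and Toric Factors of Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety and $Y$ a variety of Fano type with the same Picard number. We prove that the finite surjective morphisms $Y\to X$ have bounded degree unless $X$ has a toric direct factor. This solves the boundedness problem for morphisms between Fano manifolds of equal Picard number, in every dimension and every Picard rank. The main step shows that valuations which behave like totally invariant divisors come from one-parameter subgroups of $\Aut(X)$, even when no endomorphism is given.
\end{abstract}

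\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$.

\medskip

A normal projective variety $X$ is \emph{of Fano type} if there is a klt pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample. It \emph{has a toric factor} if $X\simeq X_0\times X'$ with $X_0$ toric of positive dimension. In that case the power maps of $X_0$ turn one finite surjective morphism $Y\to X$ into morphisms of arbitrarily large degree. We ask whether anything else can make the degrees unbounded.

For varieties with second Betti number one, Amerik conjectured that projective space is the only such target \cite[Conjecture~B]{Ame97}. Amerik--Rovinsky--Van de Ven treated threefolds \cite{ARV99}. Hwang--Mok treated morphisms between Fano manifolds of Picard number one whose target has a rational curve with trivial normal bundle \cite{HM03}. Further cases are due to Shao--Zhong \cite{SZ22}, and Kawakami--Totaro showed that failure of Bott vanishing is an obstruction \cite{KT25}.

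In higher Picard rank, the problem has mostly been studied for the iterates of an endomorphism. Fakhruddin asked whether a rationally connected manifold with a polarized endomorphism is toric \cite[Question~4.4]{Fak03}; see \cite{MZZ22} for Fano threefolds and \cite{JL26} for Galois endomorphisms. Totally invariant subvarieties are central to this question. Chang--Luo bounded their degrees by a trace splitting \cite{CL26}. Luo--Meng then proved that they are linear when $X=\PP^n$ \cite{LM26}; see also Matsuzawa--Yoshikawa \cite{MY26}.

\medskip

Our main result needs no endomorphism and allows any Picard rank.

\begin{theorem}\label{thm: degree bound}
Let $X$ be a smooth projective variety and $Y$ a variety of Fano type with $\rho(X)=\rho(Y)$, and suppose that there is a finite surjective morphism $Y\to X$. Then the degrees of such morphisms are unbounded if and only if $X$ has a toric factor.

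More precisely, write $X\simeq X_0\times X'$, where $X_0$ is toric \textup(possibly a point\textup) and $X'$ has no toric factor. Then the finite surjective morphisms $Y\to X$ induce only finitely many linear maps $N^1(X')\to N^1(Y)$.
\end{theorem}

The proof reduces to the following situation. A \emph{polarized sequence} on $X$ is a sequence of finite surjective morphisms $f_i:Y\to X$ from one normal projective variety $Y$ such that
$$ f_i^*=m_i\phi:\Pic(X)_\Q\to\Pic(Y)_\Q $$
for a fixed linear map $\phi$ and positive integers $m_i\to\infty$. There is no condition on $\rho(Y)$.

\begin{theorem}\label{thm: toric}
A smooth projective variety that admits a polarized sequence with source of Fano type is toric.
\end{theorem}

Without an endomorphism there are no totally invariant subvarieties, so we need a substitute. A divisorial valuation $v$ of $\C(X)$ is \emph{stationary} if there are valuations $w_1,\ldots,w_k$ of $\C(Y)$ such that, for every $i$, the extensions of $v$ under $f_i$ are exactly $w_1/m_i,\ldots,w_k/m_i$. For the iterates of an endomorphism of $\PP^n$, a totally invariant prime divisor is an example.

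A one-parameter subgroup $\gamma:\Gm\to\Aut(X)$ has a \emph{weight valuation} $\wt_\gamma$. It is defined by $\wt_\gamma(\sum h_j)=\min\{j:h_j\neq0\}$, where $h_j(\gamma(t)x)=t^jh_j(x)$.

\begin{theorem}\label{thm: stationary}
Let $X$ be a smooth variety of Fano type and $f_i:Y\to X$ any polarized sequence. Let $v$ be a divisorial valuation with value group $\Z$. Assume that either
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.5em]
\item $v$ is stationary, or
\item $v=\ord_B$ for a prime divisor $B\subseteq X$ such that all $f_i^{-1}(B)$ lie in one divisor of $Y$.
\end{enumerate}
Then $v=\wt_\gamma$ for a one-parameter subgroup $\gamma$ of $\Aut(X)$.
\end{theorem}

For $X=\PP^n$, this says that $v$ is monomial in suitable linear coordinates. The divisorial case of the linearity theorem thus extends to exceptional divisors, to other ambient varieties, and to maps that cannot be iterated.

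The starting point is the use of the trace in \cite{CL26,KT25}. The poles of a fixed rational vector field on $Y$ become negligible compared with the pull-back of an ample class by $f_i$. We cancel these poles by a function of nonzero trace, and take the trace of the product to obtain a vector field on $X$. The function comes from Skoda's division theorem in the form of Ein--Lazarsfeld \cite{EL99}; this step resembles Hochster--Huneke's use of elements of small order \cite{HH91}.

Several other steps adapt ideas from the study of endomorphisms. These are the log canonicity of totally invariant divisors \cite{BH14}, the flatness of logarithmic tangent sheaves \cite{MZ19,MYY24}, and the discriminant of a web of minimal rational curves \cite{HM03,HN11}.

The contribution of this paper is the treatment of arbitrary morphisms in arbitrary Picard rank. Its proof includes the rank-one case, and Section~\ref{sec: applications} deduces statements on endomorphisms and on images of toric varieties. We claim no priority for those special cases. Our bound is not effective, and we do not know whether $\rho(X)=\rho(Y)$ can be dropped from Theorem~\ref{thm: degree bound}.

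\section{Preliminaries}

Our terminology for pairs is that of \cite{KM98}. A \emph{contraction} is a surjective morphism of normal projective varieties with connected fibers. Normal projective images of varieties of Fano type are of Fano type \cite[Corollary~5.2]{FG12}. A $\Q$-factorial variety of Fano type has a finitely generated Cox ring \cite[Corollary~1.3.2]{BCHM10}, and a smooth one is rationally connected, hence simply connected. \emph{Fixed} means independent of $i$, and $o(1)$ refers to $i\to\infty$. We pass to subsequences freely.

\subsection{Valuations}

Nontrivial valuations are positive rational multiples of orders of vanishing along prime divisors on birational models. The log discrepancy $A_{X,\Delta}(u)$ is homogeneous in $u$. For a nonzero rational $l$-canonical form $\Omega$ on a smooth variety $X$, put
$$ A_\Omega(u):=A_X(u)+u(\dv\Omega)/l. $$
This number is unchanged by birational and finite pull-back. We call $\Omega$ \emph{lc} if $A_\Omega\geq0$.

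Let $f:Y\to X$ be finite and surjective. We write $w\mid u$ if the valuation $w$ of $\C(Y)$ restricts to $u$, without rescaling, and then set $A_{X,\Delta}(w):=A_{X,\Delta}(u)$. For a $\Q$-Cartier divisor $P$ on $Y$, put $\Nm P:=f_*P/\deg f$. We use four standard facts.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
\item $u(\Nm P)$ is a weighted average of the $w(P)$ with $w\mid u$.
\item If $b$ is a section of $f^*L$, the $j$-th coefficient of its characteristic polynomial is a section of $jL$. Its order along $u$ is at least $j\min_{w\mid u}w(b)$. Similarly, $u(\Tr g)\geq\min_{w\mid u}w(g)$ for $g\in\C(Y)$.
\item If $(V,\Delta)$ is a projective klt pair and $D_i$ are effective $\Q$-Cartier divisors whose numerical classes tend to zero, then $u(D_i)\leq o(1)A_{V,\Delta}(u)$, uniformly in $u$.
\item In a finitely generated multigraded algebra of sections, the asymptotic order of vanishing along $u$ is continuous on the closed cone spanned by the degrees. Indeed, it is computed by monomials in the generators, so it is piecewise linear.
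\end{enumerate}

A derivation $\xi$ of a function field is \emph{logarithmic along} $w$ if $w(\xi h)\geq w(h)$ for all $h$. An lc place of a simple normal crossing pair $(V,G)$ is monomial. Hence a section of $T_V(-\log G)$ near the generic point of its center is logarithmic along it.

\begin{lemma}\label{lem: Euler}
Let $X$ be smooth of Fano type, $v$ a valuation with value group $\Z$, and $\theta\in H^0(X,T_X)$. The stabilizer of $v$ in the linear algebraic group $\Aut^0(X)$ is closed, and its Lie algebra contains $\theta$ if $\theta$ is logarithmic along $v$. If
$$ v\bigl(\theta h/h-v(h)\bigr)>0\qquad\text{for all }h\in\C(X)^*, $$
then $\theta$ generates a one-parameter subgroup $\gamma$ with $v=\wt_\gamma$.
\end{lemma}

\begin{proof}
Let $H$ be very ample. Fixing $v$ means preserving the filtrations by $v$ of all $H^0(X,kH)$, which is a closed condition. Since $H^1(X,\OO_X)=0$, the field $\theta$ lifts to $H$. If $\theta$ is logarithmic, the lift preserves these filtrations.

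Under the last hypothesis, add a constant to the lift so that it kills a nonzero vector in the zeroth graded piece of $H^0(X,H)$. It then acts on the $j$-th graded piece by $j$. So it is diagonalizable with integer eigenvalues, and $\theta$ generates a one-parameter subgroup. A function of weight $j$ satisfies $\theta h=jh$, hence $v(h)=j$.
\end{proof}

\subsection{A trace splitting with prescribed zeros}

\begin{lemma}\label{lem: trace}
Let $(V,\Delta)$ be a projective klt pair with $-(K_V+\Delta)$ ample. There is a neighborhood of $0$ in $N^1(V)$ with the following property. Let $f:V'\to V$ be finite and surjective with $V'$ normal, and let $P\sim_\Q f^*L$ be effective, where $L$ is $\Q$-Cartier with class in this neighborhood. Then there is $g\in\C(V')$ such that $\Tr g=1$ and
$$ w(g)+A_{V,\Delta}(w)>w(P)\qquad\text{for every nontrivial }w. $$
\end{lemma}

\begin{proof}
Put $e:=\dim V+1$ and write $P=f^*L+\frac1N\dv(c)$. Choose a finite Galois extension of $\C(V)$ containing $\C(V')$ and $c_1:=c^{1/N}$. Let $c_1,\ldots,c_d$ be the conjugates of $c_1$. On a sufficiently high smooth model $p:\widehat V\to V$ of this extension, we have
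$$ P_j:=p^*L+\dv(c_j)=F+M_j. $$
Here $F\geq0$, and the $M_j$ are effective divisors spanning a free subsystem of some $|M|$.

We have $F\leq\frac1d\sum P_j=p^*\Nm P$. By (F3), if $L$ is small, then $(V,\Delta+e\Nm P)$ is klt and $-(K_V+\Delta+eL)$ is ample. The first condition shows that
$$ \mathcal L:=\lceil K_{\widehat V}-p^*(K_V+\Delta)-eF\rceil $$
is effective. We may assume that the divisor being rounded has simple normal crossing support. For $0\leq j\leq e$, the class
$$ -p^*(K_V+\Delta)-eF-jM\equiv-p^*(K_V+\Delta+eL)+(e-j)M $$
is nef and big. So $\mathcal L-jM$ has no higher cohomology, by Kawamata--Viehweg vanishing.

Now $e$ general members of the free system have no common point. Their Koszul complex shows that $\bigoplus_jH^0(\mathcal L-M_j)\to H^0(\mathcal L)$ is surjective. Thus $1=\sum g_j$, where
$$ w(g_j)+A_{V,\Delta}(w)>w(eF+M_j)\geq w(P_j) $$
for all $w$. By (F2), the trace of $g_j$ to $\C(V)$ has order greater than $-1$ along every prime divisor, so it is constant. One of these constants is nonzero, and after conjugation we may take $j=1$. A multiple of the trace of $g_1$ to $\C(V')$ is the required function.
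\end{proof}

\subsection{Equivariant sequences}

Let a torus $T$ act on $X$, with finite kernel, and on $Y$. A polarized sequence is \emph{$T$-equivariant} if $f_i(ty)=t^{m_i}f_i(y)$ and the equality $f_i^*=m_i\phi$ holds on the rational groups of $T$-linearized line bundles.

\begin{lemma}\label{lem: Rees}
Let $X$ be smooth of Fano type with a $T$-equivariant polarized sequence. Let $L$ be a linearized line bundle, and suppose that $H^0(X,lL)^T\neq0$ for a sufficiently divisible $l$. After passing to a subsequence, every Rees valuation of the base ideal $\mathfrak a$ of $H^0(X,lL)^T$ is stationary.
\end{lemma}

\begin{proof}
By (F2), the algebra $\bigoplus_kH^0(Y,kf_i^*L)^T$ is integral over the finitely generated algebra $\bigoplus_kH^0(X,kL)^T$. Up to passing to Veronese subalgebras, it is fixed. So the normalized blow-up of $\mathfrak a\OO_Y$ is fixed, and on it $\mathfrak a$ cuts out $m_iN$ for a fixed $\Q$-divisor $N$.

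The components of $N$ are the extensions of the Rees valuations of $\mathfrak a$. We may assume that each lies over the same Rees valuation $v$ for all $i$. The equation $w(m_iN)=v(\mathfrak a)$ for $w\mid v$ shows that $m_iw$ is fixed.
\end{proof}

\begin{lemma}\label{lem: degeneration}
Let $X$ be smooth of Fano type with a $T$-equivariant polarized sequence. Let $\gamma$ be a one-parameter subgroup that commutes with $T$ and is not contained in its image. If $v=\wt_\gamma$ is stationary, then $X$ has a $(T\times\Gm)$-equivariant polarized sequence.
\end{lemma}

\begin{proof}
Consider
$$ F_i:Y\times\Gm\to X\times\mathbb A^1,\qquad(y,t)\mapsto(\gamma(t)^{-m_i}f_i(y),t). $$
Let $\mathcal Y_i$ be the normalization of $X\times\mathbb A^1$ in $\C(Y)(t)$, and keep the name $F_i$ for the induced finite map. Under $F_i$, the divisor $X\times\{0\}$ corresponds to the valuation $\sum h_kt^k\mapsto\min(m_iv(h_k)+k)$ of $f_i^*\C(X)(t)$. Hence the components of the central fiber of $\mathcal Y_i$ correspond to the fixed valuations $\sum h_kt^k\mapsto\min(w_j(h_k)+k)$. So the $\mathcal Y_i$ are isomorphic in codimension one.

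The action $(a,b)(y,t)=(ay,b^{-1}t)$ of $T\times\Gm$ extends to $\mathcal Y_i$. The projection to $X$ is equivariant for the $m_i$-th power map.

Let $L$ be linearized so that $\gamma$ acts trivially on its fibers over the center of $v$. The linearization identifies $F_i^*L$ over $Y\times\Gm$ with the pull-back of $f_i^*L$. Using a $\gamma$-invariant local generator of $L$ at that center, we see that a local generator of $f_i^*L$ at the center of $w_j$ generates $F_i^*L$ along the corresponding central component. Therefore $m_i^{-1}F_i^*L$ is fixed, with its linearization. The same holds for characters, hence for every linearized $L$.

Taking $L$ ample shows that $\mathcal Y_i$ itself is fixed. The normalization of a component of its central fiber is the source of the required sequence.
\end{proof}

\subsection{A splitting criterion}

\begin{lemma}\label{lem: splitting}
Let $Q$ be a normal projective variety with no nontrivial connected finite cover that is \'etale in codimension one. Let $\pi_a:Q\to Q_a$, $a=1,2$, be contractions such that $(\pi_1,\pi_2)$ is finite and $\C(Q_1)\cap\C(Q_2)=\C$. Let $g_i:Y\to Q$ be finite surjective morphisms from a normal variety, and assume that:
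\begin{itemize}[leftmargin=2em]
\item the contraction $Y\to Y_a$ in the Stein factorization of $\pi_ag_i$ is fixed;
\item $g_i^*\pi_1^*H_1\equiv m_iA$, with $H_1$ ample, $A$ fixed, and $m_i\to\infty$.
\end{itemize}
Then the following hold.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item $(\pi_1,\pi_2):Q\to Q_1\times Q_2$ is an isomorphism.
\item Let $D\subseteq Q$ be a prime divisor. If $g_i$ is ramified along every component of $g_i^{-1}(D)$ outside a fixed divisor, then $D$ is pulled back from $Q_1$ or $Q_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that neither $Q_a$ is a point. Let $F$ be a general fiber of $\pi_2$, and put $e:=\dim F>0$. We first note:

\smallskip
$(\dagger)$ \emph{Let $Z\geq0$ on $Q$ and $P'$ on $Y$ be fixed $\Q$-divisors. Suppose that there are $J_i\in\C(Y)^*$ with $\dv(J_i)+P'\geq g_i^*Z$ along all prime divisors dominating $Y_2$. Then no component of $Z$ dominates $Q_2$.}

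\smallskip
Indeed, restrict to a general fiber of $Y\to Y_2$ and intersect with $A^{e-1}$. This shows that $m_i(Z\cdot F\cdot\pi_1^*H_1^{e-1})$ is bounded.

Let $\cG\subseteq T_Q$ be the saturated sheaf of vector fields tangent to the fibers of $\pi_1$, and let $r$ be its rank. Fix a basis $\xi_1,\ldots,\xi_r$ of the derivations of $\C(Y)$ over $\C(Y_1)$, with poles bounded by a divisor $P\geq0$. Fix also a transcendence basis $(h_b)$ of $\C(Q_2)$.

Over a dense open subset of $Q_2$, each product of $r$ of the $dh_b$ is a section of $\det\cG^\vee$. If it is nonzero with zero divisor $Z$, then the corresponding minor $J_i=\det(\xi_a(g_i^*h_b))$ satisfies $\dv(J_i)+rP\geq g_i^*Z$ there. By $(\dagger)$, these sections have no zeros in codimension one over a smaller open set $U\subseteq Q_2$. In particular, their ratios lie in $\C(Q_2)$. Hence, after shrinking $U$, the differential of $\pi_2$ identifies $\cG$ over $U$ with $\pi_2^*\mathcal H$ for a subbundle $\mathcal H\subseteq T_U$.

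The images of the fibers of $\pi_1$ are algebraic leaves of $\mathcal H$. A rational first integral of $\mathcal H$ lies in $\C(Q_1)\cap\C(Q_2)$, so $\mathcal H=T_U$. Thus $\cG$ is a flat connection on $\pi_2^{-1}(U)\to U$. Its monodromy group $\Pi\subseteq\Aut(F)$ preserves the finite map $F\to Q_1$, so it is finite.

Let $\widetilde Q_2\to Q_2$ be the associated normal $\Pi$-cover. Both $Q$ and $(F\times\widetilde Q_2)/\Pi$ are normal and finite over $Q_1\times Q_2$, and they agree over $U$. Hence they are isomorphic. Since $\Pi$ acts faithfully on both factors, $F\times\widetilde Q_2\to Q$ is \'etale in codimension one. So $\Pi$ is trivial, and (1) follows because $\pi_1$ has connected fibers.

For (2), suppose that $D$ dominates both factors. Enlarge $P$ so that it contains the given fixed divisor. If $z$ is a local equation of $D$, then $dz$ is part of a basis of $\cG^\vee$ at the generic point of $D$. Differentiation lowers the order of $g_i^*z$ by at most one. So, along divisors dominating $Y_2$,
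$$ \dv(J_i)+rP\geq g_i^*D-(g_i^*D)_{\mathrm{red}}\geq\tfrac12(g_i^*D-P). $$
This contradicts $(\dagger)$.
\end{proof}

\section{Proofs of the main results}

\subsection{Stationary valuations}

In this subsection $X$, $f_i$ and $v$ are as in Theorem~\ref{thm: stationary}. Put $n:=\dim X$ and $\K:=\C(Y)$, and abbreviate $f_i$ to $f$. Fix an ample divisor $H$ on $X$ and a klt pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample.

The letter $P$ denotes a fixed effective Cartier divisor on $Y$ whose class is a multiple of $\phi(H)$. We may enlarge it to contain any fixed divisor. Thus
$$ P\sim_\Q\epsilon f^*H,\qquad\epsilon=o(1). $$
Consider the graded algebra
$$ \cM:=\bigoplus_{k\geq0}\cM_k,\qquad\cM_k:=\{s\in H^0(X,-kK_X):v(s)\geq kA_X(v)\}, $$
and its prime ideal $\mathcal I$ defined by strict inequality.

\begin{lemma}\label{lem: complement}
The algebra
$$ \mathcal R:=\bigoplus_{L\in\Pic(X),\,j\in\Z}\{s\in H^0(X,L):v(s)\geq j\} $$
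is finitely generated. For sufficiently divisible $l$, the space $\cM_l$ is nonzero. If $\mathfrak a$ is its base ideal, then $(X,\mathfrak a^{1/l})$ is lc and $v$ is an lc place.
\end{lemma}

\begin{proof}
Fix nonzero rational $n$-forms $\omega$ on $Y$ and $\omega_X$ on $X$. Up to scaling, the extensions of $v$ lie in a fixed finite set. So we can choose $P\geq\dv\omega$ such that $A_\omega(w)\geq-w(P)$ for all $w$, and $A_\omega(w)\leq w(P)$ for $w\mid v$.

The Cartier divisor
$$ R_i:=\dv(f^*\omega_X/\omega)-f^*\dv\omega_X+P $$
is effective by the ramification formula. For $w\mid u$ it satisfies $w(R_i)=A_X(u)-A_\omega(w)+w(P)$. Put $B_i:=\Nm R_i\equiv-K_X+\epsilon H$. By (F1) and (F3),
$$ v(B_i)\geq A_X(v),\qquad u(B_i)\leq(1+o(1))A_X(u)\quad\text{for all }u. $$

Fix a small rational $\delta>0$. For large $i$, the divisor $\Delta:=(1-\delta)B_i+\delta\Gamma$ defines a klt pair with $-(K_X+\Delta)$ ample and $A_{X,\Delta}(v)\leq\delta A_X(v)$. If $v$ is exceptional, \cite[Corollary~1.4.3]{BCHM10} gives a $\Q$-factorial model that extracts only $v$. This model is of Fano type, with Cox ring $\mathcal R$. If $v$ is not exceptional, $\mathcal R$ is the extended Rees algebra of a principal ideal in the Cox ring of $X$. In both cases it is finitely generated.

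Adding a general ample $\Q$-divisor to $\Delta$ gives a klt boundary $\Q$-linearly equivalent to $-K_X$. So the asymptotic order of $\mathcal R$ along $u$ in degree $(-K_X,(1-\delta)A_X(v))$ is at most $A_X(u)$. Let $\delta\to0$ and apply (F4).
\end{proof}

Fix such an $l\geq2$ for which $\cM_l$ generates $\bigoplus_k\cM_{kl}$ and $\mathcal I_l$ generates $\mathcal I$ up to radical. Put $W:=\Proj\cM$.

\begin{lemma}\label{lem: model}
There are a fixed resolution $\widetilde Y\to Y$, a fixed reduced simple normal crossing divisor $G$ on it, and a fixed morphism $\psi:\widetilde Y\to W_Y$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item For every $i$, the map $\widetilde Y\to X\dashrightarrow W$ is $\psi$ followed by a finite morphism.
\item Every extension to $\K$ of an lc place of $(X,\mathfrak a^{1/l})$ is an lc place of $(\widetilde Y,G)$.
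\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), consider the fixed algebra of sections $\sigma$ of $k\phi(-K_X)$ with $w_j(\sigma)\geq kA_X(v)$ for all $j$. By (F2), a Veronese subalgebra is integral, hence finite, over a Veronese subalgebra of $f^*\cM$. In case (b), we have $|\cM_k|=kB+|-k(K_X+B)|$, and we use the section ring of $\phi(-K_X-B)$ instead.

Let $W_Y$ be the Proj of this algebra. Let $\widetilde Y$ resolve its base ideal in a divisible degree, and in case (b) also the given divisor containing $f^{-1}(B)$. Then (1) holds, and we can choose $G$ so that $\mathfrak a\OO_{\widetilde Y}$ is invertible with zeros in $G$ for all $i$.

Let $w$ extend an lc place, and let $s\in\cM_l$ be general. Then $\Omega:=f^*s^{-1}$ is an lc $l$-canonical form with $A_\Omega(w)=0$. The free part of $f^*\dv(s)$ does not contain the center of $w$. So near the generic point of that center, $\Omega$ has at most logarithmic poles, all along $G$. Hence $0\leq A_{\widetilde Y,G}(w)\leq A_\Omega(w)=0$.
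\end{proof}

Put $\cT:=T_{\widetilde Y}(-\log G)$. Fix an affine open set $U\subseteq\widetilde Y$ containing the generic points of all strata of $G$.

\begin{proposition}\label{prop: Euler field}
Let $(X,\Delta)$ be an lc pair with $-(K_X+\Delta)$ ample and $A_{X,\Delta}(v)<1$. Suppose that it has a unique lc place $v'$ with value group $\Z$, and that $v'$ is an lc place of $(X,\mathfrak a^{1/l})$. Then $v'=\wt_\gamma$ for a one-parameter subgroup $\gamma$ that fixes $v$.
\end{proposition}

\begin{proof}
Let $X_1\to X$ be a $\Q$-factorial model extracting only the divisor $E$ of $v'$; it is the identity if $v'$ is not exceptional. Write the pull-back of $K_X+\Delta$ as $K_{X_1}+E+\Delta_1$. The divisor $-E$ is ample over $X$. So after multiplying $\Delta_1$ by a number slightly less than one, $(X_1,E+\Delta_1)$ is plt with $-(K_{X_1}+E+\Delta_1)$ ample. Its log discrepancy function $A_1$ still satisfies $A_1(v)<1$. Adjunction gives a klt pair $(E,\Delta_E)$ with $-(K_E+\Delta_E)$ ample.

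Choose $w_0\mid v'$ for which $t:=w_0(P)$ is minimal. By (F1) and (F3), $t=o(1)$. On the normalization of $X_1$ in $\K$, the divisor
$$ P_1:=P-tf^*E\sim_\Q f^*(\epsilon H-tE) $$
is effective and does not contain the divisor of $w_0$. For large $i$, Lemma~\ref{lem: trace} applies to $(E,\Delta_E)$ and the restriction of $P_1$. It gives an element $\overline g$ of the residue field of $w_0$ with trace $1$.

Take a log resolution $Y'$ of this normalization on which all extensions of $v$ and $v'$ appear. Let $E_0\subseteq Y'$ be the divisor of $w_0$, and put
$$ \Theta:=K_{Y'}-f^*(K_{X_1}+E+\Delta_1)-P_1. $$
The coefficient of $E_0$ in $\Theta$ is $-1$, and $\overline g$ is a section of
$$ (\lceil\Theta\rceil+E_0)|_{E_0}=\lceil K_{E_0}-f^*(K_E+\Delta_E)-P_1|_{E_0}\rceil. $$
Since $\Theta-K_{Y'}$ is nef and big, $H^1(Y',\lceil\Theta\rceil)=0$. So $\overline g$ is the residue of some $g\in\K$ such that
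\begin{equation}\label{eq: g}
w(g)+A_1(w)>w(P_1)\geq0
\end{equation}
for every prime divisor $w$ of $Y'$ other than $E_0$.

For each component $G_j$ of $G$, with local equation $y_j$, the bundle $\cT|_{G_j}$ has the canonical section $y_j\partial/\partial y_j$. Lift it to $\zeta_j\in H^0(U,\cT)$. These fields are fixed, so we may assume from the start that $P$ bounds their poles on $Y$. Put $\zeta:=\sum_jw_0(G_j)\zeta_j$. By Lemma~\ref{lem: model}, $\zeta$ is logarithmic along all extensions of $v$ and $v'$. Since $w_0$ is monomial, the residue of $\zeta h/h$ at $w_0$ is $w_0(h)$. Define a derivation of $\C(X)$ by
$$ \theta(h):=\Tr\bigl(g\,\zeta(f^*h)\bigr). $$

For $w\mid v'$ other than $w_0$, \eqref{eq: g} gives $w(g)>0$. So the residue of $\theta h/h$ at $v'$ is $e\,v'(h)$, where $e$ is the ramification index of $w_0$.

If $v\neq v'$, then $w(g)>-A_1(v)>-1$ for $w\mid v$. Hence $v(\theta h/h)>-1$. This value is an integer, so $\theta$ is logarithmic along $v$.

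Finally, let $u\neq v'$ be a prime divisor of $X$, and let $h$ be regular at $u$. For $w\mid u$ we have $w(\zeta f^*h)\geq-w(P)$ and $w(g)>w(P)-1$. Thus $\theta h$ is regular at $u$. So $\theta$ is a global vector field, and Lemma~\ref{lem: Euler} applies to $\theta/e$.
\end{proof}

We cannot yet take $v'=v$, since $v$ need not be an isolated lc place. Instead we use $v'$ to specialize to a fibration with log Calabi--Yau fibers, and show that the fibers are torus orbits. We need two known results.

\begin{enumerate}[label=\textup{(K\arabic*)},leftmargin=3em]
\item Let $(V,\Delta)$ be a projective simple normal crossing pair with coefficients in $[0,1]$ and $K_V+\Delta$ pseudo-effective. If $\cG$ is the foliation by the fibers of a dominant rational map, then $K_\cG+\Delta^{\mathrm{hor}}$ is pseudo-effective \cite[Remark~3.3 and Theorem~3.4]{CP19}.
\item A pseudo-effective reflexive sheaf $\cF$ with $c_1(\cF)=0$ on a projective manifold is locally free and numerically flat \cite[Theorem~1.2]{HIM22}. Pseudo-effective means that for every $a>0$, some $(\mathrm{Sym}^{ab}\cF)^{\vee\vee}\otimes\OO(bH)$ with $b>0$ is generically generated. A numerically flat bundle is an iterated extension of unitary flat bundles \cite[Theorem~1.18]{DPS94}, so it is trivial on a simply connected manifold.
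\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm: stationary}]
\emph{Step 1: an auxiliary action.}
If $\mathcal I=0$, let $\gamma$ be the trivial one-parameter subgroup and $v'$ the trivial valuation.

Otherwise, let $lB_1$ and $lB_2$ be general members of $|\cM_l|$ and $|\mathcal I_l|$. Take a common log resolution of these two systems and of $\Gamma$ on which $v$ appears. Every divisor $u$ on it with $A_{X,B_1}(u)=0$ has $A_{X,B_2}(u)\leq0$, and the inequality is strict for $v$. Let $\kappa$ be the minimum of
$$ A_{X,\Gamma}(u)/(-A_{X,B_2}(u)) $$
over those $u$ for which it is strict. By the usual tie-breaking perturbation of $\Gamma$, we may assume that a single divisor $v'$ attains the minimum. For small rational $\delta>0$,
$$ \Delta:=(1-\delta-\kappa\delta)B_1+\kappa\delta B_2+\delta\Gamma $$
satisfies the hypotheses of Proposition~\ref{prop: Euler field}. So $v'=\wt_\gamma$, where $\gamma$ fixes $v$. By construction, $v'(\mathfrak a)=lA_X(v')$, while $v'(s)>lA_X(v')$ for $s\in\mathcal I_l$.

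In both cases, $\gamma$ acts on $\cM$ through its natural action on $-K_X$. An eigensection $s\in\cM_k$ is invariant exactly when $v'(s)=kA_X(v')$. So the invariant subalgebra $\cM^0$ is also a quotient of $\cM$, and $\Proj\cM^0$ is the center of $v'$ on $W$. Moreover, $\cM^0_l\neq0$ and $\cM^0_l\cap\mathcal I=0$.

Let $\K_0$ be the algebraic closure in $\C(X)$ of the field generated by the ratios of elements of $\cM_l^0$. Put $r:=n-\operatorname{trdeg}\K_0$. For a general $s_0\in\cM_l^0$, set $\Omega:=s_0^{-1}$. Then
\begin{equation}\label{eq: Omega}
v|_{\K_0}\text{ is trivial},\qquad A_\Omega(v)=0,\qquad\Omega\text{ is lc}.
\end{equation}
The first two assertions follow from $\cM_l^0\cap\mathcal I=0$. The third is clear if $\gamma$ is trivial. Otherwise, $s_0$ is the invariant part of a general $s\in\cM_l$. The forms $\Omega$ and $s^{-1}$ have the same residue along the divisor $E$ of $v'$, and this residue is lc by adjunction. Under an equivariant birational identification of $X$ with $E\times\Gm$, the invariant form $\Omega$ is the product of its residue with $(dt/t)^l$. So it is lc.

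\smallskip
\emph{Step 2: specializing vector fields.}
Let $S$ be a stratum of $G$, or $\widetilde Y$ itself. Choose sections of $\cT$ over $U$ that give a basis of the kernel of
$$ \cT|_S\to T_S\to\psi^*T_{\psi(S)} $$
at the generic point of $S$. Fix also $\Q$-divisors $\Phi(L)$ representing $\phi(L)$, additively in $L\in\Pic(X)$. Enlarge $P$ so that it contains the polar divisor of each chosen field plus the union of the supports of the $\Phi(L)$.

For a nonzero section $s$ of $L$, write $f^*\dv(s)-m_i\Phi(L)=\dv(h_s)$ with $h_s\in\K^*\otimes\Q$. For a chosen field $\xi$, put $\delta_\xi(s):=\xi h_s/h_s\in\K$. This is additive under products of sections, and
\begin{equation}\label{eq: delta}
\frac{\xi(s/s')}{s/s'}=\delta_\xi(s)-\delta_\xi(s'),\qquad
\dv\delta_\xi(s)+f^*\dv(s)+P\geq0.
\end{equation}
By Lemma~\ref{lem: model}, $\delta_\xi(s)$ has nonnegative order along all extensions of $v$ and $v'$.

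Choose $w\mid v'$ with $t:=w(P)$ minimal, so that $t=o(1)$. Let $S$ be its center. Then $\psi(S)$ is finite over $\Proj\cM^0$, so exactly $r$ fields $\xi_1,\ldots,\xi_r$ were chosen for $S$.

Let $\K^\flat$ be the fraction field of the graded ring $\mathrm{gr}_w\K$. Since $v'=\wt_\gamma$, the fraction field of $\mathrm{gr}_{v'}\C(X)$ is $\C(X)$. So $\K^\flat$ is a finite extension of $\C(X)$; let $f^\flat:Y^\flat\to X$ be the normalization in it. If $\gamma$ is trivial, then $f^\flat=f$.

The $\xi_a$ induce derivations $\xi_a^\flat$ of $\K^\flat$ of degree zero. They are linearly independent, because the initial forms of local coordinates adapted to $G$ are a transcendence basis of $\K^\flat$. They kill $\K_0$ by Lemma~\ref{lem: model}(1).

We now bound their poles. Grade $\mathcal R$ also by the value of $v'$ on eigensections, and let $\sigma_u$ denote its asymptotic order along $u$. Let $c$ be a section of $N\epsilon f^*H$ with divisor $NP$. It has order at least $Nt$ along every extension of $v'$, with equality at $w$. Taking initial forms in its characteristic polynomial and using (F2), we see that its initial form $c^\flat$ is a nonzero regular section on $Y^\flat$. Put
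$$ P^\flat:=\tfrac1N\dv(c^\flat)\sim_\Q\epsilon f^{\flat*}H. $$

Let $s$ be an eigensection of $L$, and let $\delta^\flat_a(s)$ be the residue of $\delta_{\xi_a}(s)$ at $w$. Apply the same argument to the section $c\,(\delta_{\xi_a}(s)f^*s)^N$. Since $\gamma$ fixes $v$, passing to an eigencomponent does not lower the order along $v$. So $c^\flat(\delta_a^\flat(s)s)^N$ satisfies a monic equation whose $j$-th coefficient lies in $\mathcal R$, in degree $jN(L+\epsilon H,v(s),v'(s)+t)$. If $\delta_a^\flat(s)\neq0$, it follows that
\begin{equation}\label{eq: specialization}
\widetilde u(\delta_a^\flat(s))+u(s)+\widetilde u(P^\flat)\geq\sigma_u\bigl(L+\epsilon H,\,v(s),\,v'(s)+t\bigr)
\end{equation}
for every valuation $\widetilde u\mid u$ of $\K^\flat$.

Let $D$ be the reduced divisorial base locus of $\cM_l^0$. Let $\cG\subseteq T_X$ be the sheaf of vector fields killing $\K_0$. Consider the reflexive sheaf of rank $r$
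$$ \cF:=\cG\cap T_X(-\log D). $$
The right side of \eqref{eq: specialization} is nonnegative. Apply this and \eqref{eq: delta} to an eigenbasis of a very ample system. We find that $\xi_a^\flat$, as a section of $f^{\flat*}T_X$, has poles bounded by $P^\flat$.

For $s=s_0$ and a component $u$ of $D$, the right side is $u(s_0)+o(1)$ by (F4). Choose eigensections $s_1,s_2$ not vanishing along $u$ such that $h=s_0s_1/s_2$ is a function. Then $u(h)>0$ and $\widetilde u(\xi_a^\flat h/h)\geq-\widetilde u(P^\flat)-o(1)$. Therefore, in codimension one, the $\xi_a^\flat$ are generically spanning sections of $f^{\flat*}\cF$ with poles bounded by
\begin{equation}\label{eq: small poles}
P':=P^\flat+\eta f^{\flat*}D,\qquad0\leq\eta=o(1).
\end{equation}

Finally, for $u=v$ the right side of \eqref{eq: specialization} is at least $v(s)$. The value of $v$ on a section is the minimum of its values on the eigencomponents. Hence
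\begin{equation}\label{eq: almost log}
\widetilde u(\xi_a^\flat h/h)\geq-\widetilde u(P')\qquad(h\in\C(X)^*,\ \widetilde u\mid u)
\end{equation}
for $u=v$. The same holds for $u=\wt_\gamma$ and $u=\wt_{\gamma^{-1}}$, because $\xi_a^\flat$ has degree zero.

\smallskip
\emph{Step 3: the sheaf $\cF$ is trivial.}
The divisor $P'$ is $\Q$-linearly equivalent to the pull-back of a class tending to zero. Taking symmetric powers of the $\xi_a^\flat$ and then traces, we see from \eqref{eq: small poles} that $\cF$ is pseudo-effective. In particular, so is
$$ c_1(\cF)=-K_\cG-D^{\mathrm{hor}}. $$

Put $B_0:=\dv(s_0)/l$. By \eqref{eq: Omega}, $(X,B_0)$ is lc, and $K_X+B_0\sim_\Q0$. Along a horizontal divisor, all nonzero elements of $\cM_l^0$ have the same order. Thus $B_0^{\mathrm{hor}}\leq D^{\mathrm{hor}}$. Apply (K1) to the positive part of the crepant pull-back of $B_0$ to a log resolution, and push forward. This shows that $K_\cG+D^{\mathrm{hor}}$ is pseudo-effective. So $c_1(\cF)=0$, and $\cF\simeq\OO_X^r$ by (K2).

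\smallskip
\emph{Step 4: the torus.}
Fix a basis $\theta_1,\ldots,\theta_r$ of $H^0(X,\cF)$, and write $\xi_a^\flat=\sum_bc_{ab}\theta_b$. Each $c_{ab}$ has poles bounded by $P'$.

Let $u$ be one of $v$, $\wt_\gamma$, $\wt_{\gamma^{-1}}$. Apply (F1) and (F3) to the sum of the effective divisors $P'$ and $\dv\det(c_{ab})+rP'$. This gives $\widetilde u\mid u$ on which both have order $o(1)$. So the entries of $(c_{ab})^{-1}$ have order at least $-o(1)$ along $\widetilde u$, and \eqref{eq: almost log} gives $u(\theta_bh/h)\geq-o(1)$. The left side is fixed, so $\theta_b$ is logarithmic along $u$. Being logarithmic along both $\wt_\gamma$ and $\wt_{\gamma^{-1}}$, it commutes with $\gamma$.

Let $\mathbf G$ be the identity component of the subgroup of $\Aut^0(X)$ that fixes $v$, commutes with $\gamma$, and acts trivially on $\K_0$. Its Lie algebra contains the $\theta_b$, so $\C(X)^{\mathbf G}=\K_0$. It preserves $\cM_l^0$ and acts on it by scalars. Thus $\Omega$ is semi-invariant.

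Suppose that $\mathbf G$ contains an additive group. Then $X$ is birational to $\mathbb A^1\times X''$, and $\Omega$ is the product of $(dz)^l$ with a form on $X''$. This is not lc at $z=\infty$. So $\mathbf G$ is a torus.

Now $X$ is equivariantly birational to $\mathbf G\times W_0$, where $\C(W_0)=\K_0$, and
$$ \Omega=\chi\cdot(d\log z_1\wedge\cdots\wedge d\log z_r)^l\cdot\Omega_0 $$
for a character $\chi$ and a form $\Omega_0$ on $W_0$. Log canonicity forces $\chi=1$. By \eqref{eq: Omega}, $v$ is an lc place of the toric boundary of $(\PP^1)^r$ over $\K_0$. Hence it is the weight valuation of a one-parameter subgroup of $\mathbf G$.
\end{proof}

\subsection{Picard number one}

\begin{proposition}\label{prop: rank one}
Let $X$ be a Fano manifold of dimension $n$ and Picard number one. If $X$ has a polarized sequence $f_i:Y\to X$ with $Y$ of Fano type, then $X\simeq\PP^n$.
\end{proposition}

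\begin{proof}
Fix a covering family of rational curves of minimal degree and a very general point $x\in X$. We use the basic theory in \cite[\S1]{Hwa01}. On the normalization of a general member $C$ through $x$,
$$ T_X|_C\simeq\OO(2)\oplus\OO(1)^p\oplus\OO^{n-1-p}. $$
Let $T_C^+\subseteq T_xX$ be the fiber of the ample part. It is the affine tangent space at $T_xC$ to the variety of minimal rational tangents $\mathcal C_x$. Its annihilator consists of the values at $x$ of the sections of $\Omega_X|_C$. For each $i$, a general member avoids $f_i(\operatorname{Sing}Y)$ and meets the branch divisor transversally at general points. So $C\times_XY$ is smooth.

\smallskip
\emph{Step 1: $\mathcal C_x$ is a union of linear spaces.}
We may assume that $p>0$. Take a very general complete intersection curve in a component of the space of members through $x$. It gives a ruled surface $S\to X$ with a section $Z$ contracted to $x$. Put $b:=-Z^2\geq1$. If $C$ is a fiber, then $C+Z/b$ is a positive multiple of the pull-back of an ample class.

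Dualizing a presentation of $T_Y$ gives an exact sequence on $Y_{\mathrm{reg}}$,
$$ 0\to\Omega_Y\to A_1^{\oplus N_1}\to A_2^{\oplus N_2}. $$
Here the $A_j$ are fixed line bundles whose classes are proportional to $f_i^*K_X$. The second map is defined on all of $Y$, and the sequence is locally split on $Y_{\mathrm{reg}}$.

Let $\widetilde S$ be a resolution of the components of $S\times_XY$ dominating $S$. Let $\widetilde C$ and $\widetilde Z$ be the inverse images of a general fiber $C$ and of $Z$. The fiber product is already smooth near these curves. For large $i$, the class $\widetilde C+\widetilde Z/b-A_j$ is nef and big. By Kawamata--Viehweg vanishing,
\begin{equation}\label{eq: surface}
H^0(\widetilde S,A_j-\widetilde C-\widetilde Z)=H^1(\widetilde S,A_j-\widetilde C-\widetilde Z)=0.
\end{equation}

Let $\alpha\in H^0(C,\Omega_X|_C)$. Pull it back to a section of $\Omega_Y|_{\widetilde C}$. Extend it as a constant along each component of $\widetilde Z$, which is contracted in $Y$. By \eqref{eq: surface}, it extends to a section of $A_1^{\oplus N_1}$ on $\widetilde S$ whose image in $A_2^{\oplus N_2}$ is zero. So it is a section of the pull-back of $\Omega_Y$ over $Y_{\mathrm{reg}}$.

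Restrict this section to the inverse image of another general fiber $C'$, and apply the trace $f_{i*}\Omega_Y\to\Omega_X$. We obtain a section of $\Omega_X|_{C'}$ with value $\deg(f_i)\alpha(x)$ at $x$. Hence $T_{C'}^+=T_C^+$. Each component of $\mathcal C_x$ therefore has constant tangent space, and is linear.

\smallskip
\emph{Step 2: a fixed web on $Y$.}
Suppose that $X\not\simeq\PP^n$, and put $k:=p+1$. By \cite[Theorem~3.1]{Ara06} and \cite[\S2]{Hwa08}, there are a $\PP^k$-bundle $V\to V_0$ and an \'etale morphism $V\to X$ of generic degree greater than one. The fibers of $V\to V_0$ are the normalizations of pairwise distinct subvarieties of $X$.

Let $\Sigma$ be a component of a general fiber of $V\times_XY\to V_0$. Since $V\times_XY\to Y$ is \'etale, $\Sigma$ has trivial normal bundle in $Y$ outside a subset of codimension two. A fixed klt log Fano pair on $Y$ restricts to such a pair on $\Sigma$, with bounded Cartier index. These pairs form a bounded family \cite[Corollary~1.8]{HMX14}. So the images of all the $\Sigma$, for all $i$, have bounded degree in $Y$.

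Take the closure of the set of these images in the Chow variety. Over a dense open subset of each component, the universal family has a simultaneous normalization. There, tangent vectors inject into sections of the normal sheaf. So every component has dimension at most $n-k$. The tangent spaces of the members through general points therefore form a fixed subvariety
$$ \mathcal W\subseteq\mathrm{Gr}(k,T_{Y^0}), $$
finite and \'etale over a dense open set $Y^0\subseteq Y_{\mathrm{reg}}$.

\smallskip
\emph{Step 3: the discriminant.}
Let $\overline V\supseteq V$ be the normalization of $X$ in $\C(V)$. Since $X$ is simply connected, $\overline V\to X$ ramifies along a prime divisor $\overline B$, with some index $q\geq2$. Let $B\subseteq X$ be its image. The compact leaves in $V$ miss $\overline B$, so $\overline B$ is invariant under their foliation. At a general point of $\overline B=(z=0)$, this foliation is spanned by $k$ fields
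$$ g_a(z,x')\,z\frac{\partial}{\partial z}+\sum_bh_{ab}(z,x')\frac{\partial}{\partial x'_b},\qquad\operatorname{rank}(h_{ab}(0,x'))=k, $$
where $(z^q,x')$ are coordinates on $X$.

At a general point of a component of $f_i^{-1}(B)$, choose coordinates $(y,x')$ with $z^q=y^e$. The $q$ determinations of $z$ give distinct local branches of $\mathcal W$. Since $z\,\partial/\partial z=(q/e)y\,\partial/\partial y$, these branches have the same limit as $y\to0$. This is impossible over $Y^0$. Hence $f_i^{-1}(B)\subseteq Y\setminus Y^0$ for every $i$.

By Theorem~\ref{thm: stationary}(b), a nonzero vector field vanishes along the ample divisor $B$. A projective manifold with such a vector field is a projective space \cite{MS78}, a contradiction.
\end{proof}

\subsection{Toric varieties}

\begin{proof}[Proof of Theorem~\ref{thm: toric}]
The variety $X$ is of Fano type. Among all equivariant polarized sequences $f'_i:Y'\to X$, choose one whose torus $T$ has maximal dimension. Its source need not be of Fano type.

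\smallskip
\emph{Step 1: base loci.}
Let $v$ be a Rees valuation as in Lemma~\ref{lem: Rees}. It is $T$-invariant, and $v=\wt_\gamma$ by Theorem~\ref{thm: stationary}. Maximal tori of the stabilizer of $v$ are conjugate, so we may assume that $\gamma$ commutes with $T$. By Lemma~\ref{lem: degeneration} and maximality, $\gamma$ lies in the image of $T$. Hence $v$ is trivial on $\C(X)^T$, and the points of its center have infinite stabilizer.

Choose an ample linearized bundle with $X^{ss}=X^s\neq\varnothing$, and put $Q:=X^s/T$. This variety is $\Q$-factorial and rationally connected, with $\C(Q)=\C(X)^T$. If $Q$ is a point, then $X$ is toric, so assume that it is not. By the previous paragraph, the asymptotic base locus of every nonzero algebra of invariant sections misses $X^s$. So \emph{every effective divisor on $Q$ is semiample}.

Call an invariant prime divisor of $X$ \emph{horizontal} if its valuation is trivial on $\C(Q)$, and \emph{vertical} otherwise. A prime divisor outside $X^s$ is a base component, hence horizontal. So the vertical divisors correspond bijectively to the prime divisors $D$ of $Q$. Let $k_D$ be the multiplicity of the pull-back of $D$ to $X^s$.

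Let $\Lambda$ be the group of $\Q$-divisors on $Q$ whose coefficient along each $D$ lies in $k_D^{-1}\Z$, modulo principal divisors. It is a subgroup of the linearized Picard group of $X$, hence torsion-free. Splitting invariant divisors into vertical and horizontal parts gives, as in \cite{HS10},
$$ \mathrm{Cox}(X)=R[x_1,\ldots,x_s],\qquad R:=\bigoplus_{\lambda\in\Lambda}H^0(Q,\lfloor\lambda\rfloor), $$
where the $x_j$ define the horizontal divisors. In particular, the nef and effective cones of $Q$ are one rational polyhedral cone $\tau$.

\smallskip
\emph{Step 2: decomposition of $R$.}
We check the hypotheses of Lemma~\ref{lem: splitting}. A connected cover of $Q$ that is \'etale in codimension one induces such a cover of $X$. Indeed, $\C(Q)$ is algebraically closed in $\C(X)$, and each prime divisor of $X$ either is trivial on $\C(Q)$ or lies over a divisor of $Q$. By purity, the cover is trivial.

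The sets $f_i'^{-1}(X^s)$ are a fixed stable locus $Y'^s$. The induced maps $g_i:Y'^s/T\to Q$ form a polarized sequence. The quotient map of $Y'^s$ has multiplicity one over all but finitely many divisors. So if $k_D>1$, then $g_i$ ramifies along all components of $g_i^{-1}(D)$ outside a fixed divisor.

Let $\tau_j$ be an extremal ray of $\tau$, and choose a facet not containing it. These faces define contractions $Q\to Q_j$ and $Q\to Q'_j$ whose product is finite. The polar divisor of a function in $\C(Q_j)\cap\C(Q_j')$ has class in both faces, so the function is constant. Lemma~\ref{lem: splitting} gives $Q\simeq Q_j\times Q_j'$, and each $D$ with $k_D>1$ comes from one factor.

The factors are rationally connected, so the class group of $Q$ is the sum of theirs. Hence $\Lambda$ and $R$ split accordingly. Doing this for every ray, we obtain
$$ \Lambda=\bigoplus_j\Lambda_j,\qquad R=\bigotimes_jR_j, $$
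where $\Lambda_j\simeq\Z$ grades $R_j$ and $\Proj R_j=Q_j$. Put $C_j:=\Spec R_j$.

\smallskip
\emph{Step 3: each $R_j$ is a polynomial ring.}
The smooth variety $X$ is the quotient of its universal torsor
$$ \widehat X\subseteq\Spec\mathrm{Cox}(X)=\prod_jC_j\times\mathbb A^s $$
by a free action of the torus $\mathbf H:=\operatorname{Hom}(\Pic(X),\Gm)$. The complement of $\widehat X$ is the common zero set of the sections of multiples of an ample divisor. These spaces of sections are sums of tensor products of graded pieces of the $R_j$ and monomials in the $x_j$. So membership in $\widehat X$ depends only on which coordinates of a point are at the vertex of $C_j$ or at the origin of $\mathbb A^1$.

Suppose first that some point of $\widehat X$ has its $j$-th coordinate at the vertex. Since $\widehat X$ is smooth, so is this vertex. Thus $R_j$ is a polynomial ring.

Otherwise, $\widehat X=C_j^*\times\widehat X'$, where $C_j^*$ is the punctured cone, and both factors are smooth. The torus $\mathbf H$ acts on $C_j^*$ through a nontrivial character $\chi$. We get a contraction $X\to Q_j$ with general fiber $F=\widehat X'/\ker\chi$. This fiber is smooth of Fano type, so its holomorphic Euler characteristic is one.

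If $\mu_k\subseteq\Gm$ fixes a point of $C_j^*$, then $\chi^{-1}(\mu_k)$ acts freely on $\widehat X'$. So $\mu_k$ acts freely on $F$, which forces $k=1$. Therefore $\Gm$ acts freely on $C_j^*$. It follows that $Q_j$ is a Fano manifold of Picard number one with Cox ring $R_j$.

Now return to the original sequence $f_i:Y\to X$. The Stein factorizations of $Y\to X\to Q_j$ share one contraction $Y\to Y_j$. They give a polarized sequence $Y_j\to Q_j$, and $Y_j$ is of Fano type. By Proposition~\ref{prop: rank one}, $Q_j$ is a projective space. So $R_j$ is again a polynomial ring.

Thus $\mathrm{Cox}(X)$ is a polynomial ring, and $X$ is toric by \cite[Corollary~2.10]{HK00}.
\end{proof}

\subsection{The degree bound}

\begin{proof}[Proof of Theorem~\ref{thm: degree bound}]
It suffices to prove the last assertion, since $f^*$ determines $\deg f$. The variety $X$ is of Fano type. So its nef and effective cones are rational polyhedral, and its nef divisors are semiample. Each cone is the product of the corresponding cones of $X_0$ and $X'$. On $X$ and $Y$, numerical and $\Q$-linear equivalence of $\Q$-Cartier divisors agree.

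Suppose that $f_i:Y\to X$ induce pairwise distinct maps on $N^1(X')$. Since $\rho(X)=\rho(Y)$, each $f_i^*$ is an isomorphism. It identifies the nef cones and the pseudo-effective cones. We may assume that all $f_i^*$ induce the same bijections on extremal rays. Then every extremal ray of either cone is an eigenline of
$$ \vartheta_i:=(f_1^*)^{-1}f_i^*. $$
The eigenvalues are positive rational numbers with bounded denominators. After passing to a subsequence, some nef ray in $N^1(X')$ has eigenvalue $m_i\to\infty$. We may also assume that the eigenvalue of each other ray equals $m_i$ either for all $i$ or for none.

Let $V_1$ be spanned by the nef rays in $N^1(X')$ with eigenvalue $m_i$, and let $V_2$ be spanned by the remaining nef rays. Then $N^1(X)=V_1\oplus V_2$. Every extremal ray of the nef or effective cone lies in $V_1$ or $V_2$, so both cones split accordingly.

Let $\pi_a:X\to X_a$ be the contraction defined by the face of the nef cone in $V_a$. The product map is finite. A prime divisor that does not dominate $X_a$ is a component of the pull-back of an ample divisor, so its class lies in $V_a$. Considering polar divisors, we get $\C(X_1)\cap\C(X_2)=\C$. The faces $f_i^*(\mathrm{Nef}(X)\cap V_a)$ are fixed, and $f_i^*=m_if_1^*$ on $V_1$. Lemma~\ref{lem: splitting} gives $X\simeq X_1\times X_2$.

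So $X_1$ is smooth of positive dimension, with $N^1(X_1)=V_1$. After clearing the denominators of the $m_i$, the Stein factorizations of $\pi_1f_i$ give a polarized sequence on $X_1$ with source of Fano type. By Theorem~\ref{thm: toric}, $X_1$ is toric.

Since $N^1(X_0)\subseteq V_2$, the projection $X\to X_0$ factors through $X_2$. Its fiber $X'$ therefore has $X_1$ as a direct factor, a contradiction.
\end{proof}

\begin{remark}
Smoothness of the target is needed in Theorems~\ref{thm: degree bound} and~\ref{thm: toric}. Let $\zeta$ be a primitive seventh root of unity. The map $\operatorname{diag}(\zeta,\zeta^2,\zeta^4)$ and the cyclic permutation of coordinates generate a nonabelian group $\Pi$ of order $21$, acting on $\PP^2$ freely in codimension one. The surface $\PP^2/\Pi$ has Picard number one and receives morphisms of unbounded degree from $\PP^2$. It is not toric, since its smooth locus has fundamental group $\Pi$.
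\end{remark}

\section{Further applications}\label{sec: applications}

The main theorems apply in particular when the morphisms come from endomorphisms of the target or of the source.

\subsection{Endomorphisms of the target}

\begin{corollary}\label{cor: endomorphisms}
Let $X\simeq X_0\times X'$ be smooth of Fano type, where $X_0$ is toric and $X'$ has no toric factor. Then every surjective endomorphism of $X$ has an iterate that descends to an automorphism of $X'$. In particular, a rationally connected projective manifold with an int-amplified endomorphism is toric.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm: degree bound} to the iterates of the endomorphism $f$, which are finite. Two of them agree on $N^1(X')$, so some $(f^k)^*$ is the identity there. By the rigidity lemma, $f^k$ descends to $X'$. The induced map fixes an ample class, so it is an automorphism.

A rationally connected projective manifold with an int-amplified endomorphism is of Fano type \cite[Corollary~6.7]{Yos21}. All eigenvalues of such an endomorphism on $N^1(X)$ have modulus greater than one \cite[Theorem~1.1]{Men20}. So $X'$ is a point.
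\end{proof}

\subsection{Endomorphisms of the source}

The next statement contains the finite case of the problem of Occhetta--Wi\'sniewski on images of toric varieties \cite{OW02}.

\begin{corollary}\label{cor: images}
Let $Y$ be of Fano type, and let $g:Y\to Y$ act on $N^1(Y)$ as multiplication by an integer $q>1$. Then every smooth projective image of $Y$ under a finite morphism is toric. This applies to every projective toric variety $Y$.
\end{corollary}

\begin{proof}
If $f:Y\to X$ is finite and surjective, the morphisms $f\circ g^i$ form a polarized sequence. Apply Theorem~\ref{thm: toric}. For toric $Y$, take $g$ to be a power map.
\end{proof}

\end{document}
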